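\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PR}{\mathbb P}
\newcommand{\PP}{\mathscr P}
\newcommand{\K}{\mathscr K}
\newcommand{\EE}{\mathscr E}
\newcommand{\cj}{\mathfrak c}
\newcommand{\dd}{\mathrm d}
\newcommand{\vv}{\varepsilon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title{\bf Poincar\'e Inequality for Entropic Measures and the Wasserstein Diffusion in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
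Let $M$ be a flat torus, a round sphere or a convex body, of any dimension $d$. For $\beta>0$ let $P_\beta$ be the entropic measure on the Wasserstein space $\PP(M)$, that is, the image of the Dirichlet process under the conjugation map of optimal transport. We establish the Poincar\'e inequality
$$\Var_{P_\beta}(F)\le \frac{C}{\beta\wedge1}\int_{\PP(M)}|\nabla F|^2\,\dd P_\beta,\qquad F\in\Lip(\PP(M)),$$
with $C$ depending only on $M$. Hence the Wasserstein diffusion over $M$ is irreducible and reaches equilibrium exponentially fast in $L^2(P_\beta)$, as was previously known for $d=1$. On two-dimensional flat tori we also show that the spectral gap is of exact order $\beta$ as $\beta\to\infty$. The main tool is a bound on the kinetic energy of solutions to the Monge--Amp\`ere equation whose atomic right-hand side varies in time.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$, or a convex body in $\R^d$. Denote by $m$ its normalized volume, and by $\PP(M)$ the set of probability measures on $M$ with the quadratic Wasserstein distance $W_2$. For $\beta>0$, the Dirichlet process $Q_\beta$ (\cite{Fer}) is the law of a random $\nu\in\PP(M)$ such that, for every partition $M_1,\dots,M_N$ of $M$ into sets of positive volume, the vector $(\nu(M_j))_{j\le N}$ has the Dirichlet distribution with parameter $(\beta m(M_j))_{j\le N}$.

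Three classical facts will be needed. First, this vector is independent of the normalized restrictions of $\nu$ to the sets $M_j$. Second, if $(y_i,s_i)$ are the points of a Poisson process with intensity $\beta m(\dd y)s^{-1}e^{-s}\dd s$, then the gamma process $\gamma=\sum_is_i\delta_{y_i}$ has the property that $\gamma/\gamma(M)$ has law $Q_\beta$ and is independent of $\gamma(M)$. Third, the Dirichlet distribution $\pi_\alpha$ with parameter $\alpha\in(0,\infty)^N$ satisfies (see \cite{S})
\begin{equation}\label{WF}
\Var_{\pi_\alpha}(f)\le\frac{\pi_\alpha(\Gamma(f))}{\alpha_1+\dots+\alpha_N},\qquad
\Gamma(f):=\sum_{i<j}s_is_j(\partial_if-\partial_jf)^2,\quad f\in C^1.
\end{equation}

Inequality \eqref{WF} gives the rate of convergence of the Wright--Fisher diffusion, and in the limit that of the Fleming--Viot process. Feng, Miclo and Wang \cite{FMW} found the exact rate for a model in which all resampling involves one distinguished type, in finite and infinite dimensions. Dynamics on general graphs with Dirichlet equilibria were then studied by Kim and Sau \cite{KS}, and by Caputo, Quattropani and Sau \cite{CQS}, who showed that the spectral gap of stochastic exchange models is attained in degree at most two. These results use the fact that the generator preserves the degree of polynomials.

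The Wasserstein diffusion has no such structure, and it is listed in \cite{FMW} among the processes whose exact rate is unknown. It is a Brownian motion on $(\PP(M),W_2)$, reversible for the entropic measure $P_\beta$, which is formally the Gibbs measure of $\beta$ times the relative entropy. Von Renesse and Sturm \cite{RS} constructed it for $d=1$. D\"oring and Stannat \cite{DS} proved, on the unit interval, Poincar\'e and log-Sobolev inequalities with constants of order $1/\beta$, although $P_\beta$ satisfies no curvature lower bound (\cite{Ch}). In higher dimensions, Sturm defined $P_\beta$ in \cite{St1} and constructed the diffusion in \cite{St2}. There he showed that it is non-degenerate, that is, its Dirichlet form is not identically zero, on spheres and tori. To our knowledge nothing has been proved about its long-time behaviour for $d\ge2$, not even irreducibility.

The difficulty is the following. For $d=1$, the quantile function of a sample of $P_\beta$ is the distribution function of a sample $\nu$ of $Q_\beta$, so it is linear in $\nu$. For $d\ge2$ the two samples are related by a Monge--Amp\`ere equation with a purely atomic right-hand side. The general stability estimates for this equation (\cite{Be,DM}) are of H\"older type, and do not bound the length of any curve.

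In this paper we prove that the Wasserstein diffusion has a spectral gap in every dimension, on a class of spaces containing flat tori, round spheres and convex bodies. The proof has two parts. If a suitable root of the mass of each atom is convex in time, then the Monge--Amp\`ere potential is almost concave in time. It is also semiconvex in space, and these opposite signs bound its mixed derivative in $L^2$, whatever the number and position of the atoms. We then construct a stationary random loop of Dirichlet processes which is of this type and has independent antipodal points.

Several ingredients come from elsewhere. The use of the Brunn--Minkowski inequality to produce subsolutions is classical, and the role of cross-curvature in the convexity of the set of potentials was found by Figalli, Kim and McCann \cite{FKM}. The comparison with an auxiliary equation in Lemma \ref{L2} is in the spirit of \cite{Ko,GPS}. The random loop is modelled on the Maurey--Pisier rotation argument for Gaussian measures (\cite{Pi}).

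The results are stated in Section 2. Section 3 contains the deterministic energy estimate, and Section 4 deduces the Poincar\'e inequality from it. Section 5 treats two-dimensional tori.

\section{Main Results}

Put $c(x,y)=\frac12\dist(x,y)^2$. Let $\K$ be the set of $c$-convex functions, that is, of continuous $u:M\to\R$ such that every $y\in M$ minimizes $u+c(x,\cdot)$ for at least one $x\in M$. For $u\in\K$, the minimizer $y_u(x)$ of $u+c(x,\cdot)$ is unique for $m$-a.e.\ $x$. We write $\MA(u)$ for the image of $m$ under $y_u$.

By the Brenier--McCann theorem (see \cite{V}), every $\nu\in\PP(M)$ equals $\MA(u)$ for some $u\in\K$, which is unique up to an additive constant. We call $u$ the potential of $\nu$. The conjugate of $\nu$ is
$$\cj(\nu):=\text{the image of $m$ under }y\mapsto\exp_y(\nabla u(y)).$$
Thus $y_u$ is the optimal map from $m$ to $\nu$, and $\cj(\nu)$ is obtained by applying its generalized inverse to $m$. Under weak convergence of $\nu$, the potentials converge uniformly modulo constants and their gradients converge in $L^2(m)$. In particular $\cj$ is continuous (\cite{St1}). The \emph{entropic measure} $P_\beta$ is the image of $Q_\beta$ under $\cj$.

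For a Lipschitz function $F$ on $(\PP(M),W_2)$ let
$$|\nabla F|(\mu):=\limsup_{\mu'\to\mu}\frac{|F(\mu')-F(\mu)|}{W_2(\mu',\mu)},$$
and for $F\in L^2(P_\beta)$ let
$$\EE_\beta(F):=\inf\Big\{\liminf_{j\to\infty}\int|\nabla F_j|^2\dd P_\beta:\ F_j\in\Lip(\PP(M)),\ F_j\to F\text{ in }L^2(P_\beta)\Big\}.$$
This is a Dirichlet form (\cite{FSS,St2}). Up to a constant time change, its diffusion is the Wasserstein diffusion of \cite{St2}. We denote its semigroup by $T_t^\beta$ and set
$$\gap(\EE_\beta):=\inf\big\{\EE_\beta(F):\ \Var_{P_\beta}(F)=1\big\}.$$

For $y\in M$, let $I_y$ be the set of $p\in T_yM$ such that $(\exp_y(tp))_{t\in[0,1]}$ is a minimizing geodesic in $M$. Let $J_y$ be the Jacobian of $\exp_y$, and put
$$h_{y,z}(p):=\tfrac12|p|^2-c(\exp_yp,z),\qquad p\in I_y,\ z\in M.$$
We use the following condition.
\begin{enumerate}
\item[\bf(H)] There is an integer $k\ge1$ such that, for all $y,z\in M$, the set $I_y$ and the function $h_{y,z}$ are convex, and $J_y^{1/k}$ is concave on $I_y$.
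\end{enumerate}

For a convex body, $I_y=M-y$, $h_{y,z}$ is affine and $J_y=1$. For a flat torus, $I_y$ is the Voronoi cell of the lattice, $h_{y,z}$ is a maximum of affine functions and $J_y=1$. So (H) holds in both cases.

For the unit sphere, $I_y$ is the ball of radius $\pi$. The convexity of $h_{y,z}$ on this ball is the ``time-convex sliding mountain'' property proved by Kim and McCann \cite{KM}. Moreover $J_y(p)=e^{(d-1)g(|p|)}$ with $g(r)=\log(r^{-1}\sin r)$. We have $g'<0$ and $g''<0$ on $(0,\pi)$, and $(g')^2/|g''|$ is bounded because it tends to $0$ and $1$ at the endpoints. Hence $e^{ag}$ is concave and decreasing for small $a>0$, and (H) holds. Condition (H) also passes to Riemannian products of closed manifolds, on adding the values of $k$.

\begin{thm}\label{T1}
Assume {\rm(H)}. There is a constant $C$, depending only on $M$, such that for all $\beta>0$,
\begin{equation}\label{PI}
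\Var_{P_\beta}(F)\le\frac{C}{\beta\wedge1}\,\EE_\beta(F),\qquad F\in L^2(P_\beta).
\end{equation}
In particular $\EE_\beta$ vanishes only on constants, and
$$\|T_t^\beta-P_\beta\|_{L^2(P_\beta)\to L^2(P_\beta)}\le e^{-(\beta\wedge1)t/C},\qquad t\ge0.$$
\end{thm}

The order $1/\beta$ as $\beta\to0$ cannot be improved in this generality. On $M=[0,1]$, take $F(\mu)=\int(3x^2-2x^3)\mu(\dd x)$. The quantile of $\mu$ at level $t$ has law Beta$(\beta t,\beta(1-t))$, so $\EE_\beta(F)=O(\beta)$. On the other hand, the law of $F$ tends to the uniform law on $[0,1]$.

For large $\beta$, we can identify the order of the spectral gap on two-dimensional tori.

\begin{thm}\label{T2}
Let $M$ be a flat torus of dimension $2$. Then
$$\inf_{\beta>0}\frac{\gap(\EE_\beta)}{\beta}>0\qquad\text{and}\qquad\limsup_{\beta\to\infty}\frac{\gap(\EE_\beta)}{\beta}<\infty.$$
\end{thm}

We do not compute the exact value of the gap. We also leave open whether it grows linearly in $\beta$ for $d\ge3$, and whether it is positive without (H).

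\section{An Energy Estimate for the Conjugation Map}

In Sections 3 and 4 we assume (H) and put $n:=d+k\ge2$. Let $D$ be the diameter of $M$. The letter $C$ denotes positive constants which may change from line to line and do not depend on $\beta$.

Every $u\in\K$ is $D$-Lipschitz, so $\osc u\le D^2$. Since $\exp_y$ is Lipschitz on $I_y$ uniformly in $y$,
\begin{equation}\label{W2}
W_2\big(\cj(\MA(u)),\cj(\MA(v))\big)\le C\|\nabla u-\nabla v\|_{L^2(m)},\qquad u,v\in\K.
\end{equation}
Functions in $\K$ are uniformly semiconvex, so $\Delta u\ge-C$ in the sense of distributions. Integration by parts gives
\begin{equation}\label{IBP}
\int\langle\nabla u,\nabla f\rangle\,\dd m\le C\int f\,\dd\tilde m,\qquad u\in\K,\ \ 0\le f\in\Lip(M).
\end{equation}
Here $\tilde m=m$ if $M$ is closed. If $M$ is a convex body, $\tilde m$ is $m$ plus the surface measure of $\partial M$. In that case one extends $u+\frac12|\cdot|^2$ to a Lipschitz convex function on $\R^d$, mollifies, and applies the Gauss--Green formula.

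\begin{lem}\label{L1}
Let $u,v\in\K$.
\begin{enumerate}
\item[$(1)$] For $\tau\in[0,1]$ the function $u_\tau:=(1-\tau)u+\tau v$ belongs to $\K$, and for every $y\in M$,
$$\MA(u_\tau)(\{y\})^{1/n}\ge(1-\tau)\MA(u)(\{y\})^{1/n}+\tau\MA(v)(\{y\})^{1/n}.$$
\item[$(2)$] $\MA(v)(v-u>a)\le\MA(u)(v-u>a)$ for every $a\in\R$.
\item[$(3)$] $\MA(u)\big(v-u>\max(v-u)-\lambda\big)\ge\lambda^d/C$ for $0<\lambda\le2D^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a continuous function $u$, let $S_u$ be the compact set of $p\in I_y$ such that $y$ minimizes $u+c(\exp_yp,\cdot)$. Equivalently,
$$u(z)-u(y)\ge h_{y,z}(p)\quad\text{for all }z\in M.$$
The sets $S_u,S_v$ are non-empty, and the convexity of $h_{y,z}$ gives $(1-\tau)S_u+\tau S_v\subset S_{u_\tau}$. As $y$ is arbitrary, $u_\tau\in\K$.

Next, $\MA(u)(\{y\})$ is a fixed multiple of $\int_{S_u}J_y(p)\,\dd p$, hence of the volume of the non-empty compact set
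$$\tilde S_u:=\{(p,w)\in S_u\times\R^k:\ |w|\le J_y(p)^{1/k}\}\subset\R^n.$$
By (H), $(1-\tau)\tilde S_u+\tau\tilde S_v\subset\tilde S_{u_\tau}$. The Brunn--Minkowski inequality gives the claim.

(2) Let $\Phi(x):=\min(v+c(x,\cdot))-\min(u+c(x,\cdot))$. For $m$-a.e.\ $x$,
\begin{equation}\label{Phi}
(v-u)(y_v(x))\le\Phi(x)\le(v-u)(y_u(x)),
\end{equation}
which implies (2).

(3) Let $y$ maximize $v-u$, and choose $x$ such that $y$ minimizes $v+c(x,\cdot)$. Then $\Phi(x)\ge\max(v-u)$. Since $\Phi$ is $2D$-Lipschitz, $\Phi>\max(v-u)-\lambda$ on the open ball of radius $\lambda/(2D)$ around $x$. This ball has measure at least $\lambda^d/C$, and we conclude by \eqref{Phi}.
\end{proof}

The next lemma is a one-sided stability estimate. It is essential that the bound is linear in $\vv$.

\begin{lem}\label{L2}
Let $u,v\in\K$ and $\vv\ge0$. If $\nu:=\MA(u)$ is purely atomic and $\MA(v)\ge(1-\vv)\nu$, then
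$$\max(v-u)-\int(v-u)\,\dd\nu\le C\vv.$$
\end{lem}

\begin{proof}
We may assume $0<\vv<1$. Put $w=v-u$. For $\lambda>0$ let
$$A=\{w\le\max w-\lambda\},\qquad\kappa=\kappa(\lambda)=\nu(A).$$
Then $\kappa=0$ for $\lambda>2D^2$, and $\kappa<1$ by Lemma \ref{L1}(3).

(a) Suppose $\kappa>2n\vv$. Let $\psi$ be the potential of $(1-\kappa)^{-1}1_{A^c}\nu$, and put
$$\tau=n\vv/\kappa<\tfrac12,\qquad U=(1-\tau)v+\tau\psi.$$
We have $(1-\vv)^{1/n}\ge1-\vv$ and $(1-\kappa)^{-1/n}\ge1+\kappa/n$. So Lemma \ref{L1}(1) gives, for $y\notin A$,
$$\MA(U)(\{y\})^{1/n}\ge\big[(1-\tau)(1-\vv)+\tau(1+\kappa/n)\big]\nu(\{y\})^{1/n}=(1+\vv\tau)\,\nu(\{y\})^{1/n}.$$
If $a<\max(U-u)$, the set $E=\{U-u>a\}$ has positive $\nu$-measure by Lemma \ref{L1}(3). If it were disjoint from $A$, summing over the atoms would give $\MA(U)(E)>\nu(E)$, contrary to Lemma \ref{L1}(2). Hence $\sup_A(U-u)=\max(U-u)$.

Since $U-u=(1-\tau)w+\tau(\psi-u)$, comparison with a maximum point of $w$ yields $(1-\tau)\lambda\le\tau\osc(\psi-u)$. Therefore
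\begin{equation}\label{a}
\lambda\kappa\le2n\vv\osc(\psi-u)\qquad\text{whenever }\kappa>2n\vv.
\end{equation}
As $\osc(\psi-u)\le2D^2$, and $\lambda\le 2D^2$ unless $\kappa=0$, we obtain in all cases
\begin{equation}\label{weak}
\nu(w\le\max w-\lambda)\le4nD^2\vv/\lambda,\qquad\lambda>0.
\end{equation}

(b) We now improve the bound on $\omega:=\osc(\psi-u)$. Assume $\omega>0$ and let
$$E'=\{\psi-u>\max(\psi-u)-\omega/2\}\subset\{u-\psi\le\max(u-\psi)-\omega/2\}.$$
Since $\MA(u)\ge(1-\kappa)\MA(\psi)$, we can apply \eqref{weak} with $(\psi,u,\kappa)$ in place of $(u,v,\vv)$. This gives $\MA(\psi)(E')\le C\kappa/\omega$. By Lemma \ref{L1}(3) and $\nu\le\MA(\psi)+1_A\nu$,
$$\omega^d/C\le\nu(E')\le C\kappa/\omega+\kappa.$$
As $\omega\le2D^2$, it follows that $\omega\le C\kappa^{1/(d+1)}$. Inserting this in \eqref{a}, we get
$$\kappa(\lambda)\le2n\vv+C(\vv/\lambda)^{1+1/d},\qquad\lambda>0.$$
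Together with $\kappa\le1$, this gives $\max w-\int w\,\dd\nu=\int_0^{2D^2}\kappa(\lambda)\,\dd\lambda\le C\vv$.
\end{proof}

\begin{prp}\label{P}
Let $\theta\in(0,1)$, let $y_1,y_2,\dots$ be distinct points of $M$, and let $p,p'\in\ell^n$ have norms at most $2$. Put
$$q_i(t)=(p_i+tp_i')^+,\qquad R(t)=\|q(t)\|_n,\qquad\nu_t=R(t)^{-n}\sum_iq_i(t)^n\delta_{y_i},$$
and assume $R\ge\theta$ on $[0,1]$. Let $u_t$ be the potential of $\nu_t$ and $\mu_t=\cj(\nu_t)$. Then $t\mapsto\nabla u_t$ is absolutely continuous in $L^2(m)$ on $[0,1]$, and
\begin{equation}\label{energy}
\int_0^1\|\partial_t\nabla u_t\|_{L^2(m)}^2\,\dd t\le C,
\end{equation}
where $C$ depends only on $M$ and $\theta$. Consequently, for $F\in\Lip(\PP(M))$,
\begin{equation}\label{path}
\big(F(\mu_1)-F(\mu_0)\big)^2\le C\int_0^1|\nabla F|^2(\mu_t)\,\dd t.
\end{equation}
\end{prp}

\begin{proof}
The function $R$ is convex and $2$-Lipschitz, so $\theta/2\le R\le5$ on $[-\theta/4,1+\theta/4]$. On this interval normalize $u_t$ to vanish at a fixed point, so that it is continuous in $t$, and put $U_t=R(t)u_t$. For $0<h<\theta/8$ write
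$$\delta_hg(t)=g(t+h)+g(t-h)-2g(t).$$
Fix a smooth $\chi\ge0$ which equals $1$ on $[0,1]$ and is supported in $(-\theta/8,1+\theta/8)$. Let $\chi_i=\chi q_i^n$ and $\bar\chi=\sum_i\chi_i=\chi R^n$. Since $n\ge2$, the derivative $\chi_i'$ is Lipschitz with constant $C(|p_i|+|p_i'|)^n$. Hence
\begin{equation}\label{chi}
\int|\delta_h\bar\chi|\,\dd t\le\sum_i\int|\delta_h\chi_i|\,\dd t\le Ch^2.
\end{equation}
For $t$ in the support of $\chi$ define
$$V_t(y):=\max_M\delta_hU_t-\delta_hU_t(y)\ge0.$$

(a) Let $\Sigma=R(t+h)+R(t-h)=2R(t)+\delta_hR(t)$ and $v=(U_{t+h}+U_{t-h})/\Sigma$. This is a convex combination of $u_{t+h}$ and $u_{t-h}$. By Lemma \ref{L1}(1) and the convexity of $q_i$,
$$\MA(v)(\{y_i\})^{1/n}\ge\frac{q_i(t+h)+q_i(t-h)}{\Sigma}\ge\frac{2q_i(t)}\Sigma=\Big(1-\frac{\delta_hR(t)}\Sigma\Big)\nu_t(\{y_i\})^{1/n}.$$
So Lemma \ref{L2} applies to $u_t$ and $v$ with $\vv=n\,\delta_hR(t)/\Sigma$. Since
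$$\delta_hU_t=\Sigma\,(v-u_t)+\delta_hR(t)\,u_t$$
and $\osc u_t\le D^2$, we obtain
\begin{equation}\label{V}
\int V_t\,\dd\nu_t\le C\,\delta_hR(t).
\end{equation}

(b) We have $\bar\chi(t)\nu_t(\{y_i\})=\chi_i(t)$. Thus, for every $y\in M$,
$$\bar\chi(t)V_t(y)=\bar\chi(t)\int V_t\,\dd\nu_t+\sum_i\chi_i(t)\big(\delta_hU_t(y_i)-\delta_hU_t(y)\big).$$
Integrate in $t$, use \eqref{V}, and move $\delta_h$ onto $\bar\chi$ and $\chi_i$. By \eqref{chi} and $\osc U_t\le5D^2$,
\begin{equation}\label{V2}
\int\bar\chi(t)V_t(y)\,\dd t\le C\int R\,\delta_h\bar\chi\,\dd t+\sum_i\int\delta_h\chi_i(t)\big(U_t(y_i)-U_t(y)\big)\dd t\le Ch^2,
\end{equation}
uniformly in $y$.

(c) Since $\nabla V_t=-\nabla\delta_hU_t$, we have $m$-almost everywhere
$$|\nabla U_{t+h}-\nabla U_t|^2+|\nabla U_{t-h}-\nabla U_t|^2=\delta_h\big(|\nabla U_t|^2\big)+2\langle\nabla U_t,\nabla V_t\rangle.$$
Integrate against $\bar\chi(t)\,\dd t\,\dd m$. The first term on the right contributes at most $Ch^2$, by \eqref{chi} and $|\nabla U_t|\le5D$. The second contributes at most $Ch^2$, by \eqref{IBP} and \eqref{V2}. As $\bar\chi\ge\theta^n$ on $[0,1]$, and $R$ is Lipschitz and bounded below, we get
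$$\int_0^1\|\nabla u_{t+h}-\nabla u_t\|_{L^2(m)}^2\,\dd t\le Ch^2,\qquad0<h<\theta/8.$$
A continuous curve in a Hilbert space whose difference quotients are bounded in $L^2$ is absolutely continuous, and its derivative obeys the same bound. This proves \eqref{energy}.

By \eqref{W2}, $F(\mu_t)$ is absolutely continuous, and its derivative is bounded in absolute value by $C|\nabla F|(\mu_t)\|\partial_t\nabla u_t\|_{L^2(m)}$. Now \eqref{path} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We first construct the random loop. Let $\varsigma$ be the uniform probability measure on the unit sphere $\mathbb S^2\subset\R^3$. Let $\Pi=\{(y_i,\sigma_i,\omega_i)\}$ be a Poisson process on $M\times(0,\infty)\times\mathbb S^2$ with intensity
\begin{equation}\label{int}
2\beta\,m(\dd y)\,(\sigma^{-1}+n)e^{-\sigma}\dd\sigma\,\varsigma(\dd\omega).
\end{equation}
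Put $\xi_i=\sigma_i^{1/n}(\omega_{i,1},\omega_{i,2})\in\R^2$. For $z\in\R^2\setminus\{0\}$ define
$$\gamma_z=\sum_i\big(\langle z,\xi_i\rangle^+\big)^n\delta_{y_i},\qquad R(z)=\gamma_z(M)^{1/n},\qquad\nu_z=\frac{\gamma_z}{\gamma_z(M)}.$$
Almost surely the $y_i$ are distinct, $T:=\sum_i\sigma_i<\infty$, and $R(z)>0$ for all $z\ne0$. The function $R$ is subadditive and positively homogeneous, and $\nu_z$ depends only on the direction of $z$. Write $e(t)=(\cos t,\sin t)$ and $\mu(t)=\cj(\nu_{e(t)})$. The law of the whole construction is invariant under rotations of $\R^2$.

Under $\varsigma$ the coordinate $\omega_1$ is uniform on $[-1,1]$. Hence the masses of $\gamma_{e(0)}$ have intensity
$$\beta\int_0^1\big(s^{-1}+nr^{-n}\big)e^{-sr^{-n}}\dd r=\frac\beta s\Big[re^{-sr^{-n}}\Big]_{r=0}^{r=1}=\frac\beta se^{-s},\qquad s>0.$$
So $\gamma_{e(t)}$ is a gamma process, and $\mu(t)$ has law $P_\beta$ for every $t$. Moreover $\mu(t)$ and $\mu(t+\pi)$ are independent, since they involve disjoint parts of $\Pi$.

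The total mass may become very small along the loop, and then Proposition \ref{P} does not apply. We therefore restrict to a suitable event. For a given $t$ put
$$a_i=\langle e(t),\xi_i\rangle,\quad b_i=\langle e(t+\tfrac\pi2),\xi_i\rangle,\quad A=\|a\|_n,\quad B=\|b\|_n.$$
For $\theta\in(0,1)$, let $G_t$ be the event that $\theta A\le B$ and
\begin{equation}\label{G}
R\big(z_1e(t)+z_2e(t+\tfrac\pi2)\big)\ge\theta\big(|z_1|A+z_2B\big)\qquad\text{for all }z_1\in\R,\ z_2\ge0.
\end{equation}

\begin{lem}\label{L3}
There are $\theta\in(0,1)$ and $C$, depending only on $n$, such that for all $\beta>0$ and $F\in L^2(P_\beta)$,
$$(\beta\wedge1)\Var_{P_\beta}(F)\le C\,\E\big[\big(F(\mu(0))-F(\mu(\pi))\big)^2\,1_{G_0}\big].$$
\end{lem}

\begin{proof}
Take $t=0$. Let $I_\pm=\{i:\pm a_i>0\}$, and let $\Pi_\pm$ be the corresponding independent parts of $\Pi$. Put $A_\pm=\|a1_{I_\pm}\|_n$ and $B_\pm=\|b1_{I_\pm}\|_n$. For a constant $\theta_0\in(0,1)$ to be chosen, consider the events
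$$H=\{\theta_0A_-\le A_+\le A_-/\theta_0\},\qquad K=\{B_-\ge\theta_0A_-\},$$
$$S_\pm=\Big\{\sum_{i\in I_\pm,\,b_i>0}|a_i|^n\ge\tfrac12A_\pm^n,\quad\sum_{i\in I_\pm,\,b_i>0}b_i^n\ge\tfrac12B_\pm^n\Big\}.$$

(a) We claim that $H\cap K\cap S_+\cap S_-\subset G_0$ for $\theta=\theta_0^2/14$. On the intersection, $A\le2A_\pm/\theta_0$ for both signs, so $A\le2B/\theta_0^2$. Let $z=(z_1,z_2)$ with $z_2\ge0$. Keep only the indices with $b_i>0$ that lie in $I_+$ if $z_1\ge0$, or in $I_-$ if $z_1<0$. This gives $R(z)\ge\frac12|z_1|A_\pm$, hence $|z_1|A\le4R(z)/\theta_0$. By subadditivity,
$$\tfrac12z_2B\le R((0,z_2))\le R(z)+|z_1|A,$$
so $z_2B\le10R(z)/\theta_0$. The claim follows.

(b) Given $(y_i,a_i,|b_i|)_i$, the signs of the $b_i$ are independent and uniform. Each of the two inequalities defining $S_+$ is an increasing event in these signs, and has conditional probability at least $1/2$ by symmetry. By Harris' inequality, $S_+$ has conditional probability at least $1/4$. The same holds for $S_-$, which depends on different signs.

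Now $\mu(\pi)$, $K$ and $S_-$ are determined by $\Pi_-$. The measure $\mu(0)$ is independent of $(A_+,\Pi_-)$, because $A_+^n$ is the total mass of the gamma process $\gamma_{e(0)}$. Therefore
\begin{align*}
\E\big[\big(F(\mu(0))-F(\mu(\pi))\big)^2\,1_{H\cap S_+}\,\big|\,\Pi_-\big]
&\ge\tfrac14\E\big[\big(F(\mu(0))-F(\mu(\pi))\big)^2\,\big|\,\Pi_-\big]\,\PR(H\,|\,\Pi_-)\\
&\ge\tfrac14\Var_{P_\beta}(F)\,\PR(H\,|\,\Pi_-).
\end{align*}
Multiplying by $1_{K\cap S_-}$ and taking expectations, we get from (a)
$$\E\big[\big(F(\mu(0))-F(\mu(\pi))\big)^2\,1_{G_0}\big]\ge\tfrac1{16}\Var_{P_\beta}(F)\,\PR(H\cap K).$$

(c) It remains to choose $\theta_0$ such that $\PR(H\cap K)\ge(\beta\wedge1)/C$. Let
$$D_1=\{\omega_1\ge\tfrac12\},\qquad D_2=\{\omega_1\le-\tfrac12,\ |\omega_2|\ge\tfrac12\},\qquad T_j=\sum_{\omega_i\in D_j}\sigma_i.$$
If $T_1\wedge T_2\ge\theta_1T$, then $A_+,A_-,B_-$ all lie in $[\frac12(\theta_1T)^{1/n},T^{1/n}]$. So $H\cap K$ holds with $\theta_0=\frac12\theta_1^{1/n}$. It suffices to find $\theta_1=\theta_1(n)>0$ with
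\begin{equation}\label{TT}
\PR(T_1\wedge T_2\ge\theta_1T)\ge(\beta\wedge1)/C.
\end{equation}
Split $\Pi$ into independent processes $\Pi'$ and $\Pi''$ according to the terms $\sigma^{-1}$ and $n$ in \eqref{int}. The sums $T_1',T_2',T'-T_1'-T_2'$ formed from $\Pi'$ are independent gamma variables, and $T'_j$ has shape parameter $2\beta\varsigma(D_j)$.

If $\beta\ge1$, the Paley--Zygmund inequality shows that $T_j'\ge\beta\varsigma(D_j)$ holds for both $j=1,2$ with probability bounded below. Since $\E T=2(n+1)\beta$, Markov's inequality gives \eqref{TT}.

If $\beta<1$, then $\Pi''$ is empty with probability at least $e^{-2n}$. The ratios $(T_1'+T_2')/T'$ and $T_1'/(T_1'+T_2')$ are independent. The first takes values in $[0,1]$ and has mean $\varsigma(D_1\cup D_2)$, so it exceeds half of this mean with probability bounded below. The second has law Beta$(2\beta\varsigma(D_1),2\beta\varsigma(D_2))$, whose density is at least $\beta/C$ on $[\frac13,\frac23]$. This gives \eqref{TT} again.
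\end{proof}

From now on $\theta$ is fixed as in Lemma \ref{L3}.

\begin{lem}\label{L4}
Almost surely, for every $F\in\Lip(\PP(M))$,
$$\int_0^{2\pi}\big(F(\mu(t))-F(\mu(t+\pi))\big)^2\,1_{G_t}\,\dd t\le C\int_0^{2\pi}|\nabla F|^2(\mu(s))\,\dd s.$$
\end{lem}

\begin{proof}
Fix $t$ such that $G_t$ holds, and consider the two segments
$$z_\pm(x)=\pm\frac{1-x}{A}\,e(t)+\frac xB\,e(t+\tfrac\pi2),\qquad x\in[0,1].$$
We have $\langle z_\pm(x),\xi_i\rangle=p_i+xp_i'$ with $\|p\|_n=1$ and $\|p'\|_n\le2$. By \eqref{G}, $R(z_\pm(x))\ge\theta$. So Proposition \ref{P} applies to both segments, which join $\mu(t)$ and $\mu(t+\pi)$ to $\mu(t+\frac\pi2)$.

Put $\ell(r)=A|\cos r|+B\sin r$ for $r\in[0,\pi]$. The point of the segments in direction $e(t+r)$ has parameter $x=B\sin r/\ell(r)$, and $|\dd x/\dd r|=AB/\ell(r)^2$. Thus \eqref{path} yields
\begin{equation}\label{ker}
\big(F(\mu(t))-F(\mu(t+\pi))\big)^2\le C\int_0^\pi|\nabla F|^2(\mu(t+r))\,\frac{AB}{\ell(r)^2}\,\dd r.
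\end{equation}

Let $\bar R=\max_sR(e(s))$ and $\varrho(s)=R(e(s))/\bar R$; these do not depend on $t$. On $G_t$ we have
$$\theta\ell(r)\le R(e(t+r))\le\ell(r),\qquad\theta B\le\bar R\le A+B\le2B/\theta,\qquad\ell(r)\ge\theta A.$$
It follows that
$$\frac{AB}{\ell(r)^2}\le\frac{B}{\theta\ell(r)}\le\frac{C}{\varrho(t+r)},\qquad\sin r\le\frac{\ell(r)}B\le C\varrho(t+r).$$
Insert these bounds in \eqref{ker}, integrate in $t$ and substitute $s=t+r$. The left-hand side in the statement is then at most
$$C\int_0^{2\pi}\frac{|\nabla F|^2(\mu(s))}{\varrho(s)}\,\big|\{r\in[0,\pi]:\ \sin r\le C\varrho(s)\}\big|\,\dd s.$$
The set in this formula has length at most a constant times $\varrho(s)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $F\in\Lip(\PP(M))$. Take expectations in Lemma \ref{L4}, and use rotation invariance and Lemma \ref{L3}. This gives
$$(\beta\wedge1)\Var_{P_\beta}(F)\le C\int|\nabla F|^2\,\dd P_\beta.$$
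The variance is continuous on $L^2(P_\beta)$, so \eqref{PI} follows from the definition of $\EE_\beta$. The estimate for $T^\beta_t$ follows from the spectral theorem.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $M$ be a flat torus of dimension $2$, and write $\|\cdot\|$ for the norm of $L^2(m)$. Here the conjugation map turns out to be Lipschitz from the Hellinger distance
$$H(\nu,\nu'):=\Big(\int\big(\sqrt{\dd\nu}-\sqrt{\dd\nu'}\big)^2\Big)^{1/2}$$
to $W_2$, so that \eqref{WF} can be used.

If $\nu=fm$ with $f$ smooth and positive, its potential is smooth and satisfies $I+\nabla^2u>0$ and $\det(I+\nabla^2u)=f$ (see \cite{CE}). Convolution with the heat kernel does not increase $H$, and gradients of potentials depend continuously on $\nu$ in $L^2(m)$. It therefore suffices to prove the deterministic estimates below for such densities. Since cofactor matrices of Hessians are divergence free, for smooth $g,w$ we have
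\begin{equation}\label{cof}
2\int g\det\nabla^2w\,\dd m=\int w\,\cof(\nabla^2g):\nabla^2w\,\dd m=-\int\langle\cof(\nabla^2g)\nabla w,\nabla w\rangle\,\dd m.
\end{equation}

\begin{lem}\label{L5}
Let $u,u'$ be the potentials of $\nu,\nu'\in\PP(M)$. Then
$$\|\nabla u-\nabla u'\|\le CH(\nu,\nu'),\qquad\|\nabla u\|\le3W_2(m,\nu).$$
\end{lem}

\begin{proof}
Let $f,f'$ be the densities, and put $w=u-u'$, $\bar u=(u+u')/2$ and $H=H(\nu,\nu')$. For positive $2\times2$ matrices $X,X'$, Minkowski's determinant inequality gives
$$\det(X-X')=2\det X+2\det X'-\det(X+X')\le\big(\sqrt{\det X}-\sqrt{\det X'}\big)^2.$$
Thus $\det\nabla^2w\le(\sqrt f-\sqrt{f'})^2$. Since $\int\det\nabla^2w\,\dd m=0$, we get
\begin{equation}\label{det}
\int|\det\nabla^2w|\,\dd m\le2H^2.
\end{equation}
Multiply the identity $f-f'=\Delta w+\cof(\nabla^2\bar u):\nabla^2w$ by $w$ and use \eqref{cof}:
\begin{equation}\label{id}
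\|\nabla w\|^2=2\int\bar u\det\nabla^2w\,\dd m-\int w(f-f')\,\dd m.
\end{equation}
As $\osc\bar u\le D^2$ and $\int|f-f'|\,\dd m\le2H$, this implies
$$\|\nabla w\|^2\le CH^2+2H\osc w.$$

By Fubini's theorem, some translate $\Omega$ of a fixed fundamental parallelogram satisfies $\osc_{\partial\Omega}w\le C\|\nabla w\|$. Aleksandrov's maximum principle \cite[Lemma 9.2]{GT} states that
$$\sup_\Omega w\le\sup_{\partial\Omega}w+C\Big(\int_\Omega|\det\nabla^2w|\Big)^{1/2}.$$
Applying it to $\pm w$ and using \eqref{det}, we find $\osc w\le C(\|\nabla w\|+H)$. The first estimate follows.

For the second, take $u'=0$ in \eqref{id}. By \eqref{cof} and $\cof(\nabla^2u)\ge-I$, we have $\int u\det\nabla^2u\,\dd m\le\frac12\|\nabla u\|^2$. Hence $\|\nabla u\|^2\le2\int u\,\dd(m-\nu)$. Now integrate the inequality
$$u(x)-u(y)\le\langle\nabla u(x),x-y\rangle+\tfrac12|x-y|^2$$
against an optimal coupling of $m$ and $\nu$, using nearest lifts to $\R^2$. With $W=W_2(m,\nu)$ we obtain $\|\nabla u\|^2\le2W\|\nabla u\|+W^2$, so $\|\nabla u\|\le3W$.
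\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(a) Let $F\in\Lip(\PP(M))$. Partition $M$ into sets $M_1,\dots,M_N$ of positive volume and diameter at most $\vv$. Write a sample of $Q_\beta$ as $\nu=\sum_js_j\nu_j$, where $\nu_j$ is the normalized restriction to $M_j$, and put $\mu=\cj(\nu)$. Given $(\nu_j)$, the vector $s$ has a Dirichlet distribution whose parameters add up to $\beta$. Let $\phi(s)=F(\cj(\sum_js_j\nu_j))$. We have
$$H\Big(\sum_js_j\nu_j,\sum_js_j'\nu_j\Big)=|\sqrt s-\sqrt{s'}|,$$
and $4\Gamma(\phi)$ is the squared gradient of $\phi$ as a function of $\sqrt s$ on the unit sphere. By Lemma \ref{L5} and \eqref{W2}, $\phi$ is Lipschitz in $\sqrt s$, and $\Gamma(\phi)\le C|\nabla F|^2(\mu)$ for almost every $s$.

Inequality \eqref{WF} applies to $\phi$.\footnote{Apply it to mollifications of the Lipschitz function $s\mapsto\phi(s^\eta)$, where $s^\eta=(1-\eta)s+\eta(1/N,\dots,1/N)$. The carr\'e du champ of this function is at most $\Gamma(\phi)(s^\eta)$. Then let $\eta\to0$, using that $\Gamma(\phi)$ is bounded and that the law of $s^\eta$ converges in total variation.} Hence
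$$\E\big[\Var\big(F(\mu)\,|\,(\nu_j)\big)\big]\le\frac C\beta\int|\nabla F|^2\,\dd P_\beta.$$
Changing $(\nu_j)$ moves $\nu$ by at most $\vv$ in $W_2$, and $F\circ\cj$ is uniformly continuous. So the variance of $\E[F(\mu)\,|\,(\nu_j)]$ tends to $0$ as $\vv\to0$. We obtain $\beta\Var_{P_\beta}(F)\le C\int|\nabla F|^2\dd P_\beta$, and therefore $\gap(\EE_\beta)\ge\beta/C$.

(b) Fix a smooth function $g\not\equiv0$ with $m(g)=0$, and let $F(\mu)=\mu(g)$. Then $\EE_\beta(F)\le\sup|\nabla g|^2$. Let $\mu=\cj(\nu)$ and let $u$ be the potential of $\nu$. Taylor's formula and \eqref{cof} give, respectively,
$$\mu(g)=\int\langle\nabla g,\nabla u\rangle\,\dd m+O(\|\nabla u\|^2),\qquad\nu(g)=-\int\langle\nabla g,\nabla u\rangle\,\dd m+O(\|\nabla u\|^2).$$
By Lemma \ref{L5},
\begin{equation}\label{lin}
|\mu(g)+\nu(g)|\le CW_2(m,\nu)^2.
\end{equation}

Let $\nu$ have law $Q_\beta$ with $\beta\ge2$. Its Fourier coefficients satisfy $\E|\hat\nu(\zeta)|^2=1/(1+\beta)$ for all non-zero frequencies $\zeta$. As in \cite{AST}, we smooth $\nu$ by the heat kernel at time $1/\beta$, and use the inequality $W_2(m,\nu')\le2\|\nu'-m\|_{\dot H^{-1}(m)}$ of \cite{Pe}. This gives
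$$\E W_2(m,\nu)^2\le\frac C\beta+\frac C\beta\sum_{\zeta\ne0}\frac{e^{-2|\zeta|^2/\beta}}{|\zeta|^2}\le\frac{C\log\beta}\beta.$$
By the gamma representation and the central limit theorem, $\sqrt\beta\,\nu(g)$ converges in law to $N(0,m(g^2))$ as $\beta\to\infty$. By \eqref{lin}, so does $\sqrt\beta\,F(\mu)$. Hence
$$\liminf_{\beta\to\infty}\beta\Var_{P_\beta}(F)\ge m(g^2)>0,$$
which proves the second assertion.
\end{proof}

\end{document}
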